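\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Positive metric entropy in the restricted planar circular four body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The restricted planar circular four body problem (RPC4BP) describes a massless body attracted by three primaries which rotate at the vertices of Lagrange's equilateral triangle. We prove that, for a nonempty open set of masses, it has positive metric entropy: the bounded orbits with a positive Lyapunov exponent fill a set of positive Lebesgue measure.

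These orbits are nearly parabolic and have large angular momentum. From an exponentially small splitting computation we deduce that renormalized Poincar\'e maps of the RPC4BP approximate every area preserving map of the disc. We combine this with an open set of maps of the disc which have positive metric entropy.
\end{abstract}

\maketitle

\section{Introduction}

In the RPC4BP three primaries, of masses $m_0,m_1,m_2$, rotate uniformly at the vertices of an equilateral triangle, and a massless body moves in their plane under their Newtonian attraction. We normalize the total mass and the side of the triangle to one. The masses are determined by the complex number $\mu=\sum m_ke^{2\pi ik/3}$, which vanishes when they are equal, and the primaries are located at $a_ke^{it}$, where $a_k=(e^{2\pi ik/3}-\mu)/\sqrt3$. Write the position of the massless body as $re^{i(t-\ell)}$, let $y=\dot r$, and let $J$ be its angular momentum. The motion is Hamiltonian with respect to the form $dy\wedge dr-dJ\wedge d\ell$ and the function
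\begin{equation}\label{H}
H=\frac{y^2}{2}+\frac{J^2}{2r^2}-\frac1r-J+W(r,\ell),\qquad
W=\frac1r-\sum_k\frac{m_k}{|r-a_ke^{i\ell}|}.
\end{equation}
We work on the levels $H=-G$ with $G$ large, where $G$ is approximately the angular momentum of the nearly parabolic orbits.

Chaotic motions have been constructed in many problems of this kind. Moser \cite{Mo}, following Sitnikov and Alekseev, found a horseshoe near the parabolic orbits of the Sitnikov problem. This was extended to the restricted planar circular three body problem in \cite{LS,GMS}, to the restricted isosceles problem in \cite{GPSV}, and to the planar three body problem in \cite{GMPS}. The last three papers take the angular momentum large and measure an exponentially small splitting of the manifolds of infinity. Later work has produced chaotic sets of full Hausdorff dimension \cite{GK,GMP} and blenders \cite{GP}. None of these results gives a chaotic set of positive Lebesgue measure. They leave open whether an initial condition chosen at random can be chaotic or, in the terms of Pesin's formula \cite{Pe}, whether the metric entropy can be positive.

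This question is hard for any smooth conservative system with elliptic islands. Maps of the disc with positive metric entropy were built by Katok \cite{Ka} and, close to the identity, by Berger and Turaev \cite{BT}. For the standard map with large parameter the question was settled only recently, in \cite{OA}; see also \cite{Sl}. Our main result answers it for the RPC4BP.

\begin{thm}\label{main}
For all $\mu^*,G^*>0$ there is a nonempty open set of parameters $(\mu,G)$, with $|\mu|<\mu^*$ and $G>G^*$, for which the following holds. The level $H=-G$ contains a compact invariant set, free of collisions, in which the orbits with a positive Lyapunov exponent have positive Liouville measure. The flow on this set has positive metric entropy.

In particular, for a nonempty open set of masses, the bounded orbits with a positive Lyapunov exponent have positive Lebesgue measure in the four dimensional phase space.
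\end{thm}

To our knowledge, this is the first result of this type for a restricted or unrestricted Newtonian $N$ body problem. Newton's law is not perturbed: only the masses and the initial conditions are chosen.

The second result is a step in the proof. The section of distant apocenters $\{H=-G,\ y=0,\ r>G^3,\ J<G\}$ has coordinates $(\ell,J)$. Its Poincar\'e map $\mathcal P_{\mu,G}$ is exact symplectic where it is defined. Throughout, maps are $C^\infty$, and area preserving maps are understood to preserve orientation.

\begin{thm}\label{univ}
Let $g$ be an area preserving embedding of a closed disc $D$ into $\R^2$. Then $g$ is a $C^\infty(D)$ limit of maps $\psi^{-1}\circ\mathcal P_{\mu,G}^{\,n}\circ\psi$, where the charts $\psi$ have constant Jacobian, $\mu\to0$ and $G\to\infty$.
\end{thm}

Approximation properties of this kind go back to \cite{Tu,GTS}. The closest earlier result is due to Garrido and Mart\'in \cite{GM}, who approximate any $g$ in a restricted circular problem with a suitably chosen number of primaries. In Theorem \ref{univ} three primaries suffice for all $g$. The many free parameters which are needed come from the choice of the orbit, through Kronecker's theorem.

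The other ingredient of Theorem \ref{main} is an open set of maps of the disc with positive metric entropy. The theorem of \cite{OA} concerns the exact standard map on the torus, so we cannot quote it. We follow its strategy: the shortfall of growth, the estimate of cancellations at matched scales, the product estimate across a fast segment, and the capped shortfall all come from \cite{OA}. We apply these ideas to maps for which cancellations are controlled by a convexity property, and we replace the limit measures of \cite{OA} by a direct summation over scales. The resulting proof is given in full.

Our argument uses the threefold symmetry of three equal primaries. It does not cover the restricted three body problem, nor the isosceles problem of \cite{GPSV}. The orbits we find are bounded, so they have no bearing on the measure of oscillatory motions.

Section \ref{s2} reduces both theorems to three independent statements. The first, on entropy, is proved in Section \ref{s3}, and the second, on perturbations of the standard map, in Section \ref{s4}. The third concerns the RPC4BP and occupies Sections \ref{s5}--\ref{s7}. Notation is local to each of these three parts.

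\section{Description of the proof of Theorems \ref{main} and \ref{univ}}\label{s2}

Let $\mathcal F$ be a family of area preserving maps, and let $g$ be an area preserving map defined on a disc, on the plane or on a cylinder. We say that $\mathcal F$ \emph{simulates} $g$ if the following holds for every compact set $Q$ in the domain of $g$, every $k$ and every $\varepsilon>0$. There are $f\in\mathcal F$, $n\ge1$ and an embedding $\psi$ of a neighbourhood of $Q\cup g(Q)$, with constant Jacobian, such that $\psi^{-1}f^n\psi$ is defined on $Q$ and is $\varepsilon$-close to $g$ in $C^k(Q)$.

Limits of simulated maps are simulated. The relation is also transitive: if $\mathcal F$ simulates every member of $\mathcal F'$, and $\mathcal F'$ simulates $g$, then $\mathcal F$ simulates $g$.

\begin{thm}\label{open}
There are an integer $k$ and an area preserving diffeomorphism $g$ of a closed disc $D$ with the following property. Every area preserving embedding $D\to\R^2$ which is sufficiently $C^k$ close to $g$ has a compact invariant set in which the points with a positive Lyapunov exponent have positive area.
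\end{thm}

The link between this theorem and the RPC4BP is the family $\mathcal H$ of maps of the cylinder $\R/6\pi\Z\times\R$ given by
\begin{equation}\label{fam}
\bar p=p+k\sin q+\Re\big(\nu e^{iq/3}\big),\qquad \bar q=q+\bar p,\qquad k>0,\quad\nu\in\mathbb C .
\end{equation}
For $\nu=0$ this is a triple cover of the standard map, with three saddles. The parameter $\nu$ changes their relative heights.

\begin{thm}\label{sim}
The family $\mathcal H$ simulates every area preserving embedding of a closed disc into $\R^2$.
\end{thm}

\begin{thm}\label{kepler}
For all $\mu^*,G^*>0$, the maps $\mathcal P_{\mu,G}$ with $|\mu|<\mu^*$ and $G>G^*$ simulate every member of $\mathcal H$.
\end{thm}

Theorem \ref{univ} follows from Theorems \ref{sim} and \ref{kepler} by transitivity.

To obtain Theorem \ref{main}, apply Theorem \ref{univ} to the map $g$ of Theorem \ref{open}. We find $\mu,G,n,\psi$ such that $\psi^{-1}\mathcal P_{\mu,G}^{\,n}\psi$ lies in the neighbourhood of $g$ given by that theorem. With the same $n$ and $\psi$ this remains true for nearby $(\mu,G)$, because the Poincar\'e map depends analytically on the parameters and always preserves $dJ\wedge d\ell$. The orbits of the flow through the resulting compact invariant set form a compact set without collisions, and their return times are bounded. Hence the flow has a positive Lyapunov exponent on a subset of positive Liouville measure. Its entropy is positive by Pesin's formula \cite{Pe}. The last assertion of Theorem \ref{main} follows by integrating in $G$.

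\section{An open set of maps with positive entropy}\label{s3}

\subsection{A class of maps of the torus}

Fix $0<\alpha<1/4$. Let $w$ be the smooth even function of period $1/2$ which on $[0,1/2]$ equals
\[
w(x)=\tfrac12\exp\Big(-\frac1{\alpha^2-(x-1/4)^2}\Big)\quad\text{if }|x-1/4|<\alpha,
\]
and is zero otherwise. On this interval $1/w$ is a power series in $(x-1/4)^2$ with positive coefficients. Therefore
\begin{equation}\label{convex}
(1/w)^{(4)}\ge c>0\qquad\text{wherever }w>0 .
\end{equation}
Let $M$ be large, with $M\int_0^{1/2}w\in\Z$, and define on $\mathbb T^2=\R^2/\Z^2$
\[
f_0(x,y)=\Big(M\int_0^xw-y,\ x\Big).
\]
Let $\mathcal N_M$ be the set of area preserving diffeomorphisms $f$ such that $f-f_0$ and $f^{-1}-f_0^{-1}$ have $C^6$ norm less than $M^{-10}$. These maps satisfy $\|Df^{\pm1}\|\le M$, and their derivatives up to order six are $O(M)$. The set $\mathcal N_M$ is preserved if we invert $f$ and exchange $x$ with $y$.

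\begin{thm}\label{torus}
If $\alpha$ is close enough to $1/4$, and then $M$ is large enough, every $f\in\mathcal N_M$ has a positive Lyapunov exponent on a set of area greater than $1/2$.
\end{thm}

We write $\PP$ and $\E$ for area and integral, and $z_j=(x_j,y_j)=f^j(z)$, using lifts to the plane when we differentiate. Put $A_{i,j}=Df^{j-i}(z_i)$ and $d(i,j)=\log_M\|A_{i,j}\|$. Then $d$ is a stationary pseudometric on $\Z$, and $d(i,j)\le|i-j|$. Define
\[
\sigma(i,j)=j-i-d(i,j),\qquad X_l(j)=\frac{\sigma(j,j+l)}{l},\qquad
(i|k)_j=\frac{d(j,i)+d(j,k)-d(i,k)}2 .
\]
We call $\sigma(i,j)$ the \emph{shortfall} of $[i,j]$. It changes by at most $2$ when an endpoint moves by one, and for $i\le j\le k$
\begin{equation}\label{super}
\sigma(i,k)=\sigma(i,j)+\sigma(j,k)+2(i|k)_j\ge\sigma(i,j)+\sigma(j,k).
\end{equation}

Let $T_j=\|A_{0,j}\|$, and let $v_j$ be a unit vector most contracted by $A_{0,j}$. Writing $A_{i,k}=A_{0,k}A_{0,i}^{-1}$ in singular bases gives
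\begin{equation}\label{angle}
\max\{|v_i\wedge v_k|,T^{-2}\}\le\frac{\|A_{i,k}\|}{T_iT_k}=M^{-2(i|k)_0}\le|v_i\wedge v_k|+T^{-2},
\end{equation}
where $T=\min(T_i,T_k)$. Consequently, for any integers $j,i_0,\dots,i_m$,
\begin{equation}\label{chain}
M^{-2(i_0|i_m)_j}\le2\sum_{s<m}M^{-2(i_s|i_{s+1})_j}.
\end{equation}
We call a component $q$ of $f^j$ \emph{dominant} if $|\nabla q|\ge T_j/3$. A unit vector in $\ker dq$ has an image of length $1/|\nabla q|$. So, for a dominant component, $\ker dq$ makes an angle $O(T_j^{-2})$ with $v_j$.

\begin{lem}\label{aval}
Let $l$ be even, $1/l\le\epsilon\le1/20$ and $b-a\ge l$. If $X_l(j)\le\epsilon$ for $a\le j\le b-l$, then $\sigma(a,b)\le8\epsilon(b-a)$.
\end{lem}

\begin{proof}
Divide $[a,b]$ by points $a_s=a+sl/2$, the last step being possibly shorter. We show by induction that $(a|a_{s+1})_{a_s}\le\epsilon l/2+1$. By \eqref{super}, $(a_{s-1}|a_{s+1})_{a_s}\le\epsilon l/2$. By the inductive hypothesis,
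\[
(a|a_{s-1})_{a_s}=d(a_{s-1},a_s)-(a|a_s)_{a_{s-1}}>\epsilon l/2+1 .
\]
Now \eqref{chain}, for the chain $a_{s-1},a,a_{s+1}$, gives the claim. Thus $\sigma(a,a_2)\le\epsilon l$, and each further step adds at most $4\epsilon l$.
\end{proof}

Fix $\eta=10^{-3}$ and $\delta=10^{-6}$. In the proofs of the next two propositions the constants may depend on $\alpha$, but they are absorbed by powers of $M$. The constants in the statements are absolute.

\subsection{Long cancellations are rare}

\begin{prop}\label{cancel}
If $M$ is large, then for all $n\ge100$
\[
\PP\big\{\sigma(-n,0)\le\delta n,\ \ \sigma(0,n)\le\delta n,\ \ (-n|n)_0\ge3n/4\big\}\le2^{-n}.
\]
\end{prop}

\begin{proof}
On this event $|v_n\wedge v_{-n}|\le M^{-3n/2}$. By the symmetry of $\mathcal N_M$ it is enough to treat the part where $v_n$ satisfies $|dx|\le2|dy|$. We bound its length on each horizontal circle.

\emph{Step 1: matched indices.} Put $\tau_j=\log_MT_j$. Call $j\in[0,n]$ \emph{good} if $(\tau_i-\tau_j)/(i-j)\ge1-\eta$ for all $i\in[0,n]$, $i\ne j$. The sequence $j-\tau_j$ increases from $0$ to at most $\delta n$. A greedy covering by disjoint intervals shows that at most $2\delta n/\eta$ indices are not good. Define good indices $k$ for the sequence $\tau_{-k}$ in the same way.

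For each good $j\in[n/4,n/2]$ choose $k$ with $|\tau_j-\tau_{-k}|\le1/2$. The values $\tau_j$ at good indices are $(1-\eta)$-separated, so each $k$ is chosen at most twice. Hence there are at least $n/5$ pairs with both indices good. Keeping every fourth one, we get $p=\lfloor n/20\rfloor$ pairs along which $j$ and $k$ increase and $L=\max(T_j,T_{-k})$ grows by a factor at least $M^3$ each time. Attach to each pair the integer $g$ with $M^{g\eta}\le L<M^{(g+1)\eta}$. The list of triples $(j,k,g)$ takes at most $C^n$ values. Fix one list and one horizontal circle, and let $S$ be the corresponding set of points.

\emph{Step 2: derivatives before a good index.} Let $j$ be good at $z$, let $i\le j$ and $s=j-i$. We claim that
\begin{equation}\label{der}
\|\partial^mDf^i(z)\|\le CT_i\big(T_jM^{-0.9(s+1)}\big)^m,\qquad1\le m\le4 .
\end{equation}
These derivatives do not change if $f$ is replaced near each point of the orbit by its Taylor polynomial of degree five. We do so, and consider the complex ball of radius $\rho=M^{0.9(s+1)}/T_j$ around $z$. Denote by primes the matrices along the orbit of a point of this ball. We have
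\begin{equation}\label{tele}
A'_{0,b}-A_{0,b}=\sum_{0\le a<b}A_{a+1,b}\,(A'_{a,a+1}-A_{a,a+1})\,A'_{0,a}.
\end{equation}
Let $\bar T_a=T_jM^{-(1-\eta)(j-a)}\ge T_a$, and suppose that $\|A'_{0,a}\|\le2\bar T_a$ on the ball for $a<b$, where $b\le i$. The orbits are then at distance at most $2\rho\bar T_a\le1$ at time $a$, and \eqref{tele} is bounded by
\[
C\sum_{a<b}M^{b-a}\rho\bar T_a^2\le C\rho\bar T_b^2M^{-1+2\eta}\le M^{-0.09}T_b ,
\]
because $T_b\ge T_jM^{b-j}$. By induction this holds for all $b\le i$, and Cauchy's estimate gives \eqref{der}.

The same computation for $f$ itself shows that $Df^b$, $b\le j$, has relative variation $o(1)$ on the real ball of radius $1/T_j$. So \eqref{der} holds on all of this ball.

\emph{Step 3: convexity.} Take a triple $(j,k,g)$ of the list and $z_*=(x_*,y_*)\in S$. The numbers $T_i$ and $L$ now refer to $z_*$. For a function $q$ put $R(q)=\partial_yq/\partial_xq$. We claim that
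\begin{equation}\label{four}
\partial_x^4\big(R(y_{-k-1})-R(x_{j+1})\big)\ge cM^{-1}L^2\qquad\text{for }|x-x_*|\le M^{-3\eta}/L .
\end{equation}
Let $q_i$ be the component of $f^i$ with the larger gradient at $z_*$, and let $t_i=\partial_xq_i$. Since $|\nabla y_i|\le2T_{i-1}$ and $j$ is good, $q_i=x_i$ for $i=j,j+1,j+2$. Let $i_0=j-\lfloor3\tau_j/4\rfloor$. By \eqref{angle}, the lines of the vectors $v_i$, $i_0\le i\le n$, differ by angles $o(1)$. Hence $|t_i|\ge T_i/C$ for $i_0\le i\le j+2$. Moreover
\begin{equation}\label{incr}
R(q_{i+1})-R(q_i)=\frac{\partial_xq_i\,\partial_yq_{i+1}-\partial_yq_i\,\partial_xq_{i+1}}{t_it_{i+1}},
\end{equation}
and by area preservation the numerator is, up to sign, an entry of $Df(z_i)$. For $i_0\le i<j$ and $s=j-i$, \eqref{der} bounds the fourth derivative of \eqref{incr} by
\[
CM(T_iT_{i+1})^{-1}(T_jM^{-0.9s})^4\le CT_j^2M^{-1.6s}.
\]
It also gives $|\partial_x^4R(q_{i_0})|\le CT_j^{1.3}$. Therefore $|\partial_x^4R(x_j)|\le CM^{-1.6}T_j^2$.

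The term $i=j$ is larger. Its numerator is $-1+O(M^{-10})$. Let $t_*=t_j(z_*)$ and $\xi=t_*(x-x_*)$. By \eqref{der}, with errors measured in $C^4$ as functions of $\xi$,
\[
t_j/t_*=1+O(M^{-0.9}),\qquad t_{j+1}/(Mt_*)=w(x_j(z_*)+\xi)+O(M^{-0.9}).
\]
Since $T_{j+1}\ge M^{1-\eta}T_j$, this value of $w$ is at least $M^{-\eta}/4$ on our interval. Hence, in $C^4$,
\[
Mt_*^2\big(R(x_{j+1})-R(x_j)\big)=-1/w(x_j(z_*)+\xi)+o(1),
\]
and \eqref{convex} gives $-\partial_x^4R(x_{j+1})\ge cM^{-1}T_j^2$.

For the backward orbit the computation is the same, with $y_{-k},y_{-k-1}$ in place of $x_j,x_{j+1}$. The only difference is that the numerator is now $+1+O(M^{-10})$. Thus $\partial_x^4R(y_{-k-1})\ge cM^{-1}T_{-k}^2$. The two contributions have the same sign in \eqref{four}, which is therefore proved.

\emph{Step 4: covering.} At any point of $S$, \eqref{incr} gives $|R(x_{j+2})-R(x_{j+1})|\le CM^{-3+3\eta}T_j^{-2}$. By \eqref{angle} and goodness, the angle between $\ker dx_{j+2}$ and $v_n$ is smaller than this. The same holds backwards. Since $v_n$ and $v_{-n}$ almost coincide, all points of $S$ satisfy
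\[
|R(y_{-k-1})-R(x_{j+1})|\le CM^{-2+5\eta}L^{-2}.
\]
If $u^{(4)}\ge\lambda>0$ on an interval, the set $\{|u|\le\epsilon\}$ consists of at most four intervals of length $O((\epsilon/\lambda)^{1/4})$. Put $\ell_g=M^{-(g+4)\eta}$. By \eqref{four}, the part of $S$ in any interval of length $\ell_g$ is covered by four intervals of length $M^{-1/5}\ell_g$. Cover these by intervals of the length attached to the next triple, which at most doubles the total length, and repeat. We obtain $|S|\le2(8M^{-1/5})^p$. For $M$ large, summing over the $C^n$ lists proves the proposition.
\end{proof}

\subsection{The two ends of a fast segment}

\begin{prop}\label{prod}
Let $M$ be large, $l\ge1/\delta$ even and $b\ge10l$. Let $\mathsf B$ be the event that $X_l(j)\le\delta$ for $0\le j\le b$. If $u,v\ge0$ have Lipschitz constant at most $\Lambda$, then
\[
\E\big[u(X_l(0))\,v(X_l(b))\,\mathbf 1_{\mathsf B}\big]\le C\Big(\E\,u(X_l(0))+\frac\Lambda l\Big)\Big(\E\,v(X_l(0))+\frac\Lambda l\Big).
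\]
\end{prop}

\begin{proof}
We first construct long stable curves. Suppose that $T_j(z)\ge M^{(1-\eta)j}$ for $1\le j\le n$. Let $q$ be the component of $f^n$ with the larger gradient at $z$, and let $e$ be a unit vector in $\ker dq$. Summing \eqref{angle} over consecutive indices gives $|e\wedge v_j|\le CM^{\eta-2(1-\eta)j}$. Hence
\begin{equation}\label{contr}
|A_{0,j}e|\le CM^{-(1-3\eta)j},\qquad1\le j\le n .
\end{equation}
The case $j=1$ shows that $e$ is almost vertical. The same bound holds with $v_k$ in place of $e$ when $j\le k\le n$. Therefore
\begin{equation}\label{rest}
\|A_{j,k}\|\le|A_{0,j}v_k|\,T_k+T_j/T_k\le CT_kM^{-(1-3\eta)j}.
\end{equation}

Follow the level curve of $q$ from $z$ up to vertical distance one, as long as $\|A'_{0,k}-A_{0,k}\|\le T_k/10$ for all $k\le n$. Then \eqref{contr} holds along the curve, so that $|z'_j-z_j|\le CM^{-(1-3\eta)j}$. As $y_{j+1}-x_j$ is a $C^1$ small function of $z_j$, we get $|x'_j-x_j|\le CM^{-(1-3\eta)(j+1)}$ for $j<n$. Thus $\|A'_{j,j+1}-A_{j,j+1}\|\le CM^{1-(1-3\eta)(j+1)}$. Now \eqref{tele} and \eqref{rest} give
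\[
\|A'_{0,k}-A_{0,k}\|\le CT_k\sum_{j\ge1}M^{-(1-6\eta)j}=o(T_k).
\]
So the curve extends over the whole vertical range. It is almost vertical, and $\nabla q$ has relative variation $o(1)$ on it. In particular, sliding along these level curves from one horizontal line to another is injective and has derivative $1+o(1)$. For $f^{-1}$ we obtain almost horizontal curves with the same properties.

On $\mathsf B$ we have $\sigma(0,b+l)\le8\delta(b+l)$ by Lemma \ref{aval}. By \eqref{super} and a greedy covering, at least half of the times $m\in[4l,b-3l]$ satisfy $d(m,j)\ge(1-\eta)|j-m|$ for all $j\in[0,b+l]$. Averaging over $m$, we may replace $\mathsf B$ by this condition for one fixed $m$. At the cost of a factor $4$ we may also fix the two components $q$ which define the curves through $z_m$. Let $Z\subset[0,1)^2$ be the resulting set of points $z_m$.

Along the stable curve of a point of $Z$, the matrix $A_{b,b+l}$ changes by at most $1/2$, because $b-m\ge3l$. So $X_l(b)$ changes by at most $1/l$. Likewise $X_l(0)$ changes by at most $1/l$ along the unstable curve.

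Let $\pi^+$ be the projection to $\{y=0\}$ along stable curves, and $\pi^-$ the projection to $\{x=0\}$ along unstable curves. The map $(\pi^+,\pi^-)$ has Jacobian $1+o(1)$ on $Z$. It is injective there, since an almost vertical and an almost horizontal graph meet at most once. Our integral is therefore at most
\[
2\int_{\pi^-Z}\big(u(X_l(0))+\Lambda/l\big)\,dy\ \int_{\pi^+Z}\big(v(X_l(b))+\Lambda/l\big)\,dx .
\]
Slide $\pi^+Z$ to each height $y\in[0,1]$ and integrate in $y$. The curves stay in $-1\le x\le2$, so the second integral is at most $6(\E\,v(X_l(0))+3\Lambda/l)$. The first is treated in the same way.
\end{proof}

\subsection{Summation over the scales}

In this subsection all constants are absolute, and the scales $l,n,N$ are powers of two. By \eqref{super}, $e_n=\E X_n(0)$ is nondecreasing. Let $n_*$ be a large power of two and $n_0=n_*^2$. We shall find $C$ and $\bar e>0$, independent of $n_*$, such that
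\begin{equation}\label{key}
N\ge n_0,\quad e_N\le\bar e\quad\Longrightarrow\quad e_{2N}\le C\Omega,\qquad\text{where }\ \Omega=e_N^2+e_{2n_0}+1/n_* .
\end{equation}

This implies Theorem \ref{torus}. Indeed, decrease $\bar e$ so that $\bar e<1/2$ and $C\bar e\le1/3$, and take $n_*\ge3C/\bar e$. If $w(x_j)\ge w_0>0$ for $0\le j<n$, then $T_n\ge(Mw_0/2)^n$ for large $M$. Hence $\limsup_{M\to\infty}e_n\le n(1-4\alpha)$, and we can choose $\alpha$ and then $M$ so that $Ce_{2n_0}\le\bar e/3$. By induction $e_N\le\bar e$ for all $N$. The top Lyapunov exponent is therefore at least $(1-\bar e)\log M$ on average, while it never exceeds $\log M$.

We now prove \eqref{key}. For $0<c<\delta/6$, let $u_c$ be the continuous piecewise linear function which equals $1$ on $[c,\delta/6]$ and vanishes outside $[c/2,\delta/3]$. Only finitely many values of $c$ will be used.

\begin{lem}\label{marg}
If $\bar e$ is small and $n_*$ is large in terms of $c$, then
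\[
\sum_{n_*/16\le l\le N/2}\E\,u_c(X_l(0))\le C_c\,(e_N+1/n_*).
\]
\end{lem}

\begin{proof}
Let $V_l=\E(X_l(0)-X_l(l))^2$. The variable $X_{2l}(0)\in[0,1]$ exceeds the average of $X_l(0)$ and $X_l(l)$ by a nonnegative amount of mean $e_{2l}-e_l$. Squaring, we get
\[
V_l/4\le\E X_l(0)^2-\E X_{2l}(0)^2+2(e_{2l}-e_l),
\]
so that $\sum_{l\le N/2}V_l\le12e_N$.

Outside an event of probability $C_c(V_l+e_{2l}-e_l)$, the numbers $X_l(sl)$ and $X_{2l}(sl)$, $0\le s\le10$, are all within $c/4$ of $X_l(0)$. If in addition $u_c(X_l(0))>0$, then $X_l(j)\le\delta$ for $0\le j\le10l$, and $X_l(10l)\ge c/4$. Proposition \ref{prod} with $v(x)=4x/c$ shows that $\beta_l=\E\,u_c(X_l(0))$ satisfies
\[
\beta_l\le C_c(V_l+e_{2l}-e_l)+C_c(\beta_l+1/l)(e_N+1/l).
\]
Absorb the term $\beta_l$ on the right and sum over $l$.
\end{proof}

Put $\delta_1=\delta/96$, and call an interval \emph{fast} if its shortfall is at most $\delta_1$ times its length. The next lemma says that a fast interval can nearly always be prolonged on one side.

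\begin{lem}\label{ext}
Given an integer $D\ge1$, let $\mathsf F_n$ be the event that there is a fast interval $[a,a+n]\subset[-Dn,Dn]$ with $\sigma(-Dn,a)>\delta_1n$ and $\sigma(a+n,Dn)>\delta_1n$. Then $\sum_{n_*\le n\le N}\PP(\mathsf F_n)\le C_D\Omega$.
\end{lem}

\begin{proof}
Let $l=n/16$ and $c=\delta_1/(16D)$. On $\mathsf F_n$ we have $X_l(j)\le\delta/6$ for $a\le j\le a+15l$. By Lemma \ref{aval}, there are a last $i\in[-Dn,a]$ and a first $k\in[a+15l,Dn]$ at which $X_l>c$. Since $X_l(j)$ changes by at most $2/l$ per step, $X_l(j)\le\delta/6$ for all $j\in[i,k]$.

Move $i$ and $k$ inwards to the nearest multiples of $\lfloor cl/4\rfloor$. Then $u_{c/2}(X_l(i))=u_{c/2}(X_l(k))=1$, and there are at most $C_D$ possible pairs $(i,k)$. By Proposition \ref{prod},
\[
\PP(\mathsf F_n)\le C_D\big(\E\,u_{c/2}(X_l(0))+1/l\big)^2 .
\]
Lemma \ref{marg} completes the proof.
\end{proof}

\begin{lem}\label{trans}
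Let $\mathsf E_n$ be the event that $\sigma(-n,n)\ge\delta_1n/2$ and $[-n,n]$ contains a fast interval of length $n$. Then $\sum_{n_0\le n\le N}\PP(\mathsf E_n)\le C\Omega$.
\end{lem}

\begin{proof}
Let $m=\lfloor\delta_1n/8\rfloor$ and $l=n/D$, where $D$ is a fixed power of two so large that $16l\le\delta m$. Let $\mathsf U_n$ be the event that $[-2n,2n]$ contains no fast interval of length $n$.

The event $\mathsf U_{Dl}\setminus\mathsf U_l$ is contained in the event $\mathsf F_l$ of Lemma \ref{ext} with constant $2D$. Also $\PP(\mathsf U_l)\le e_l/\delta_1$. Summing over $n_*\le l\le N/D$ and telescoping,
\begin{equation}\label{stuck}
\sum\PP(\mathsf U_l\setminus\mathsf U_{Dl})=\sum\big[\PP(\mathsf U_l)-\PP(\mathsf U_{Dl})+\PP(\mathsf U_{Dl}\setminus\mathsf U_l)\big]\le C\Omega .
\end{equation}

Suppose that $\mathsf E_n$ holds, and consider the intervals $[p-2l,p+2l]\subset[-n,n]$ with $p\in l\Z$. If one of them contains no fast interval of length $l$, then a translate of $\mathsf U_l\setminus\mathsf U_{Dl}$ holds, and this case is controlled by \eqref{stuck}. So assume that each of them contains one. By Lemma \ref{ext} we may also assume that $\mathsf F_l$, with constant $D$, fails.

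Let $a^-$ be the largest point with $\sigma(-n,a^-)\le l$, and $a^+$ the smallest point with $\sigma(a^+,n)\le l$. No fast interval of length $l$ lies in $(a^-,a^+)$, so $a^+-a^-\le6l$. If $p$ is the largest multiple of $l$ not exceeding $a^-$, then $\sigma(-n,p)\le l$ and $\sigma(p,n)\le15l$. By \eqref{super}, $(-n|n)_p\ge m$, and in particular $p\pm m\in[-n,n]$. Both $(p-m|-n)_p$ and $(p+m|n)_p$ are at least $m-15l$. So \eqref{chain} gives $(p-m|p+m)_p\ge3m/4$.

Thus the event of Proposition \ref{cancel}, with length $m$, occurs at one of $2D+1$ times $p$. This has probability at most $(2D+1)2^{-m}$, and the sum of these numbers over $n\ge n_0$ is $O(1/n_*)$.
\end{proof}

To finish the proof of \eqref{key}, put $\chi(x)=\min(x,\delta_1)$ and $\tilde e_n=\E\,\chi(X_n(0))$. Then $\delta_1e_n\le\tilde e_n\le e_n$, and $\tilde e_{2n}-\tilde e_n$ is the mean of
\[
Y_n=\chi(X_{2n}(-n))-\tfrac12\chi(X_n(-n))-\tfrac12\chi(X_n(0)).
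\]
If neither half of $[-n,n]$ is fast, then $Y_n=0$. If one half is fast and $\sigma(-n,n)\ge\delta_1n$, then $\mathsf E_n$ holds and $Y_n\le1$.

In the remaining case $\sigma(-n,n)<\delta_1n$, and $Y_n=(-n|n)_0/n$. Let $m\ge n_0$ be the smallest power of two such that $\sigma(-m',m')<\delta_1m'$ for all powers of two $m'\in[m,n]$. For $m\le m'<n$ we have $(\pm m'|\pm2m')_0\ge m'/2$. Applying \eqref{chain} to the chain $-m,-2m,\dots,-n,n,\dots,2m,m$ gives
\[
M^{-\sigma(-m,m)}\le2M^{-2(-n|n)_0}+8M^{-m}.
\]
Hence $(-n|n)_0\le\sigma(-m,m)+1\le m$. If $m>n_0$, then $\mathsf E_m$ holds, by the minimality of $m$. Altogether,
\[
\tilde e_{2n}-\tilde e_n\le2\sum_{n_0\le m\le n}\frac mn\,\PP(\mathsf E_m)+\frac{2n_0e_{2n_0}+1}{n}.
\]
Summing over $n_0\le n\le N$ and using Lemma \ref{trans}, we obtain \eqref{key}. Theorem \ref{torus} is proved.

\subsection{From the torus to the disc}

We deduce Theorem \ref{open} by passing to a quotient, as in \cite{Ka}. The map $f_0$ commutes with $z\mapsto-z$. It fixes two of the four half-integer points, exchanges the other two, and is a rigid quarter turn near each of them. The quotient $\mathbb T^2/\pm$ is a sphere with four cone points. We make it smooth by doubling the angle and halving the action in symplectic polar coordinates at these points. Then $f_0$ descends to a smooth area preserving diffeomorphism $g_0$.

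Compose $g_0$ with a very small integrable twist, supported in four small round annuli around the cone points, and call the result $g$. Let $D$ be the complement of a still smaller round disc around a fixed cone point. We identify $D$ with a Euclidean disc by an area preserving diffeomorphism.

Let $\tilde g$ be an area preserving embedding $C^k$ close to $g$, with $k$ large. By Moser's twist theorem \cite{Mo2}, applied to $\tilde g$ or to $\tilde g^2$, there are four circles in the annuli which bound a compact $\tilde g$-invariant region $X$. Between these circles and the cone points $g^{-1}\tilde g$ is exact and close to the identity, so we can cut off its generating function there. This gives an area preserving diffeomorphism of the sphere which equals $\tilde g$ on $X$ and $g_0$ near the cone points. It has a lift in $\mathcal N_M$. The lift of $X$ has area greater than $1/2$, so by Theorem \ref{torus} the exponent is positive on a subset of $X$ of positive area. \qed

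\section{From three saddles to arbitrary maps}\label{s4}

We prove Theorem \ref{sim} through two intermediate families. On the plane put
\[
\mathsf K(\theta,w)=(\theta,w+\sin\theta),\qquad\mathsf T_i(\theta,w)=(\theta+c_i+\tau_iw,w).
\]
Let $\mathcal S$ be the family of maps obtained by applying successively
\begin{equation}\label{six}
\mathsf K,\mathsf T_1,\mathsf K,\mathsf T_2,\mathsf K,\mathsf T_0,\mathsf K,\mathsf T_2,\mathsf K,\mathsf T_1,\mathsf K,\mathsf T_0,
\qquad\tau_0>0>\tau_1,\tau_2,\quad c_i\in\R .
\end{equation}
Let $\mathcal O$ be the family of kicked oscillators
\begin{equation}\label{osc}
(x,y)\mapsto(\kappa x-y+K\cos x,\ x),\qquad\kappa,K\in\R .
\end{equation}

\subsection{The motion near the separatrices}

Write $k=2\cosh h-2$ in \eqref{fam} and use the coordinates $(q,p/h)$. For $\nu=0$ and small $h$ the map $F_0$ is $O(h^2)$ close to the time $h$ flow of $\ddot q=\sin q$. Its saddles $q=0,2\pi,4\pi$ are joined by six arcs, which are permuted transitively by the symmetries $q\mapsto q+2\pi$ and $(q,p)\mapsto(-q,-p)$. We use two published results.

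\emph{Uniform normal form} (Fontich and Sim\'o \cite{FS}). On a complex neighbourhood of the saddle of size independent of $h$, there are real analytic area preserving coordinates $(u,s)$ in which
\[
F_0(u,s)=\big(e^{h\Lambda(us)}u,\ e^{-h\Lambda(us)}s\big),\qquad\Lambda(0)=1 .
\]
The change of coordinates, its inverse and $\Lambda$ are bounded uniformly in $h$.

The involution $(q,p)\mapsto(-q,-p)$ commutes with $F_0$, and so reads $(u,s)\mapsto(-u,-s)$. Define
\[
E=h\int_0^{us}\Lambda,\qquad t^{\rm out}=\frac{\log|u|}{h\Lambda(us)},\qquad t^{\rm in}=-\frac{\log|s|}{h\Lambda(us)} .
\]
Both $(t^{\rm out},E)$ and $(t^{\rm in},E)$ are canonical coordinates in which $F_0$ is $(t,E)\mapsto(t+1,E)$. Orbits with $E>0$ pass over the saddle, and orbits with $E<0$ turn back. Using $O(1/h)$ iterates of $F_0$, we extend the charts $(u,s)$, with uniform bounds, beyond the middle of each arc. There the outgoing chart of one saddle overlaps the incoming chart of the next. The transition $(t,E)\mapsto(t',E')$ is the same on all six arcs. Put $\Theta(t)=E'(t,0)$.

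\emph{Splitting of separatrices} (Gelfreich \cite{Ge}). As $h\to0$, uniformly for real $t$,
\[
\Theta(t)=-\epsilon_h\big(\sin2\pi(t-t_h)+o(1)\big),\qquad\text{where }\ \epsilon_h>0,\quad h\log\epsilon_h\to-\pi^2 .
\]

The functions $t'-t$ and $E'$ are $1$-periodic in $t$, and are holomorphic and $O(1/h)$ for $|\Im t|\le c/h$, $|E|\le ch$. So they differ from their means in $t$ by $O(e^{-c/h})$. Since the Jacobian is one, $\partial_EE'=1+O(e^{-c/h})$. By the three lines theorem $\Theta/\epsilon_h$ is bounded on every strip of fixed width, so the asymptotic formula also holds on such strips. Hence, for bounded $\Im t$ and $|E|\le C\epsilon_h/h$,
\begin{equation}\label{arc}
t'=t+{\rm const}+O(e^{-c/h}),\qquad E'=E-\epsilon_h\big(\sin2\pi(t-t_h)+o(1)\big).
\end{equation}

\begin{lem}\label{HS}
The family $\mathcal H$ simulates every member of $\mathcal S$.
\end{lem}

\begin{proof}
The map \eqref{fam} is $F_0\circ S$, where $S$ is the time one flow of the Hamiltonian $U(q)$ given by $-hU'=\Re(\nu e^{iq/3})$. Take numbers $W_i=2\pi/(h\tau_i)+O(1)$, $i=0,1,2$. There is a unique $\nu$ for which $U(2\pi i)-\epsilon_hW_i$ does not depend on $i$, and then $U=O(\epsilon_h/h)$. Near the saddle $2\pi i$ we use the variables
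\[
\theta=2\pi(t^{\rm out}-t_h),\qquad E=-\epsilon_h(W_i+w),
\]
with $w$ and $\Im\theta$ bounded.

Follow an orbit from the region $|u|\asymp|s|\asymp\sqrt{\epsilon_h}/h$ near one saddle to the corresponding region near the next one. This takes $O(h^{-2})$ steps. Each application of $S$ moves $(u,s)$ by $O(\epsilon_h/h)$. It therefore changes $t$ by an exponentially small amount, and changes $E$ by $-\partial_tU+O(\epsilon_h^2/h^2)$. The orbit stays within $O(\sqrt{\epsilon_h}/h)$ of a separatrix, so we may evaluate $\partial_tU$ on the separatrices with a total error $o(\epsilon_h)$.

The sum of these increments is a Riemann sum, with step $h$ in pendulum time, of a function whose derivatives are $O(\epsilon_h/h)$ and decay exponentially at both ends. It equals the integral, that is $U(\text{first saddle})-U(\text{second saddle})$, up to $O(h\epsilon_h)$. By the choice of $\nu$ and by \eqref{arc}, the passage along an arc is therefore
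\[
w\mapsto w+\sin\theta+o(1).
\]

At the saddle $2\pi i$ we have $t^{\rm out}=t^{\rm in}+\log|us|/(h\Lambda)$. So, modulo $2\pi$, the next value of $\theta$ is
\[
\theta+C_h+\frac{2\pi}h\log|W_i+w|+o(1)=\theta+C_h+\frac{2\pi}h\log|W_i|+\tau_iw+o(1),
\]
where $C_h$ is the same for all arcs and saddles. We choose the bounded term in $W_i$ so that $C_h+2\pi h^{-1}\log|W_i|=c_i$ modulo $2\pi$.

Since $W_0>0>W_1,W_2$, the orbit leaves the saddle $0$, passes over $2\pi$ and $4\pi$, turns back at $6\pi$, passes over $4\pi$ and $2\pi$, and turns back at $0$. This is the sequence \eqref{six}. Changing the number of iterates by one shifts $\theta$ by $2\pi$, so a suitable iterate converges to the required map of the plane. The convergence holds on complex neighbourhoods, and hence with all derivatives.
\end{proof}

\subsection{The kicked oscillator}

\begin{lem}\label{SO}
The family $\mathcal S$ simulates every member of $\mathcal O$.
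\end{lem}

\begin{proof}
Let $\tau_1\to0$. The block $\mathsf K,\mathsf T_1,\mathsf K$ converges to
\[
\mathsf K_a(\theta,w)=\big(\theta+c_1,\ w+a\sin(\theta+c_1/2)\big),\qquad a=2\cos(c_1/2).
\]
After a cyclic permutation, which is a conjugacy, \eqref{six} becomes the block $\mathsf K,\mathsf T_0,\mathsf K$ followed by $\mathsf T_2,\mathsf K_a,\mathsf T_0,\mathsf K_a,\mathsf T_2$. For large $\tau$ and fixed $A,\beta$ take
\[
\tau_2=-\tau,\quad\tau_0=2\tau-2+\beta/\tau,\quad a=A\tau^{-3},\quad c_1=\pi+O(\tau^{-3}),\quad c_2=-c_1,\quad c_0=0 .
\]
Let $u/\tau$ and $v/\tau$ be the values of $\theta$ at the first and the second kick of the first block. The coordinates $(u,v)$ have constant Jacobian, and we keep them in a bounded complex set. After this block
\[
\theta=v/\tau,\qquad w=v/\tau+(v-u)/(2\tau^2)+O(\tau^{-3}).
\]
The arguments of the sine in the two kicks $\mathsf K_a$ are $-\pi/2-v+O(1/\tau)$ and $\pi/2+v+O(1/\tau)$. So at the end of the cycle
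\[
\hat\theta=v/\tau+(-2+\beta/\tau)w-2A\tau^{-2}\cos v+O(\tau^{-3}),\qquad\hat w=w+O(\tau^{-3}).
\]
The new coordinates are $\hat u=\tau\hat\theta$ and $\hat v=\hat u+\tau\tau_0(\hat w+\sin\hat\theta)$, that is,
\[
\hat u=-v+O(1/\tau),\qquad\hat v=u+(2\beta-2)v-4A\cos v+O(1/\tau).
\]
With $x=v$ and $y=-u$ the limit is \eqref{osc}, with $\kappa=2\beta-2$ and $K=-4A$.
\end{proof}

When its linear part has finite order, the corresponding power of \eqref{osc} is quasiperiodic in space. This is the origin of the stochastic webs of \cite{ZS}. We use it to turn the position of the orbit into a control.

\begin{lem}\label{Oall}
The family $\mathcal O$ simulates every area preserving embedding of a closed disc into $\R^2$.
\end{lem}

\begin{proof}
\emph{Step 1.} We first simulate the flow map, for a time $2\pi m$ with $m\in\mathbb N$, of
\begin{equation}\label{control}
\dot\xi=\eta,\qquad\dot\eta=-\xi+a(t)\cos\xi+b(t)\sin\xi ,
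\end{equation}
where $a,b$ are arbitrary piecewise constant functions. Let $N$ be a large prime, $\alpha=2\pi m/N$, $\kappa=2\cos\alpha$ and $K=K_0\alpha^2$, with $K_0>\max\sqrt{a^2+b^2}$. For $Z\in\mathbb C$ the sequence $X_j=\Re(Ze^{ij\alpha})$ has period $N$ and solves the linear part of \eqref{osc}. Substituting $x_j=X_j+\xi_j$ gives
\[
\xi_{j+1}-2\cos\alpha\ \xi_j+\xi_{j-1}=K_0\alpha^2\cos(\xi_j+X_j).
\]
The numbers $e^{ij\alpha}$, $0\le j\le N-2$, are linearly independent over $\mathbb Q$. By Kronecker's theorem the vectors $(X_0,\dots,X_{N-2})$ are dense in $(\R/2\pi\Z)^{N-1}$. We can therefore prescribe these phases as accurately as we wish.

Choose them so that the average of $K_0\cos(\xi+X_j)$ over the steps $2i$ and $2i+1$ is $a(2i\alpha)\cos\xi+b(2i\alpha)\sin\xi$. In the variables $\xi_j$ and $\eta_j=(\xi_j-\xi_{j-1})/\alpha$, the recurrence is then a consistent Euler scheme for \eqref{control}. The last step, which is not controlled, is $O(\alpha)$ close to the identity. So the $N$-th iterate converges to the flow map as $N\to\infty$, with all derivatives.

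\emph{Step 2.} Let $S_U(\xi,\eta)=(\xi,\eta+U(\xi))$. Let $\mathcal V$ be the set of periodic $U$ for which $S_U$ is a $C^\infty_{\rm loc}$ limit of flow maps of \eqref{control} whose durations tend to zero. This set is closed under sums and limits, and contains all first harmonics. We enlarge it by a saturation argument, as in \cite{DN}.

Let $\Phi_\epsilon$ be the flow with $a=b=0$, and suppose that all real multiples of $U$ lie in $\mathcal V$. For $t\ge0$ and $c=\sqrt{2t/\epsilon}$, the map $S_{-cU}\Phi_\epsilon S_{cU}$ is the time $\epsilon$ flow of $\frac12(\eta+cU)^2+\frac12\xi^2$. As $\epsilon\to0$ it converges to $S_{-t(U^2)'}$. Hence $-t(U^2)'\in\mathcal V$.

The choice $U=\cos(j\xi+b)$, with $b$ arbitrary, shows that if $\mathcal V$ contains all harmonics of order $j$, it contains those of order $2j$. The choice $U=\cos\xi+\cos(j\xi+b)$ then gives the order $j+1$ from the orders $2,2j,j-1$. Thus $\mathcal V$ contains every smooth $2\pi$-periodic function with mean zero.

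\emph{Step 3.} Put $(u,v)=(\xi/\rho,\epsilon\eta/\rho)$. As $\epsilon\to0$, the map $\Phi_{2\pi+\epsilon t}$ converges to $D^t(u,v)=(u+tv,v)$. For $\rho$ small, any polynomial shear $(u,v+P(u))$ coincides on a given compact set with some $S_U$, $U\in\mathcal V$. So we simulate every product of polynomial shears and of maps $D^{t_i}$ with $\sum t_i=0$; the short times used by the shears are subtracted from one of the free flights. The condition on the $t_i$ can be removed, since the composition of $D^t$ with $(u,v-2u/t)$ has order four.

These products are dense; compare \cite{Tu}. Indeed, they include $SL(2,\R)$, and hence the flows of the Hamiltonians $(au+bv)^j$, which span all polynomials. An area preserving embedding $g$ of a disc centered at $0$ is joined to its differential by the isotopy $(g(tz)-g(0))/t$. It is therefore the time one map of a time dependent Hamiltonian flow. Approximate the Hamiltonian by polynomials, piecewise constant in time, and apply the Lie--Trotter formula.
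\end{proof}

Theorem \ref{sim} follows from Lemmas \ref{HS}, \ref{SO} and \ref{Oall}.

\section{The incoming and outgoing manifolds in complex domains}\label{s5}

We return to \eqref{H}. Our aim is to compute the change of energy of a nearly parabolic orbit between two apocenters, and so to justify, for this problem, the Kepler map of comet dynamics \cite{Pt}. As in \cite{GMS,GPSV}, we continue the orbits to complex phases, close to the singularities of the parabola.

We regard $\mu$ and $\bar\mu$ as independent complex variables of modulus at most $G^{-1/2}$. Constants do not depend on $G$.

\subsection{The unperturbed solutions}

Expanding the Newtonian potentials gives
\begin{equation}\label{multi}
W=-\sum_{j+k\ge2}b_jb_kM_{jk}\frac{e^{i(j-k)\ell}}{r^{j+k+1}},\qquad M_{jk}=\sum_im_ia_i^j\bar a_i^k ,
\end{equation}
where $(1-x)^{-1/2}=\sum b_jx^j$. For $\mu=0$ we have $M_{jk}=0$ unless $3$ divides $j-k$, and $W$ is even in $\ell$.

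Solve $H=-G$ for $J$, on the branch close to $G$, and write the solution as $G+I+P$, where $G+I$ is the solution for $W=0$. With $\ell$ as time, $I+P$ is a Hamiltonian for $(r,y)$. It satisfies
\begin{equation}\label{P}
P\Big(1-\frac{2(G+I)+P}{2r^2}\Big)=W .
\end{equation}
For $W=0$ the function $I$ is the Kepler energy. In Levi-Civita's variables, the Kepler orbit with energy $I$ and angular momentum $J=G+I$ is given by $r=ab$, $e^{if}=a/b$ and $d\sigma=r\,ds$. Here $f$ is the true anomaly, $\sigma$ is the time from the pericenter, and
\begin{equation}\label{LC1}
a,b=\frac{J}{\sqrt{1+e}}\,\mathsf c\pm\frac i2\sqrt{1+e}\;\mathsf s,\qquad e=\sqrt{1+2IJ^2},
\end{equation}
with $\mathsf c=\cosh(s\sqrt{I/2})$ and $\mathsf s=\sinh(s\sqrt{I/2})/\sqrt{I/2}$.

The function $\nu=\sigma-f$ is the time conjugate to $I$, so the equations of motion are
\begin{equation}\label{eqs}
\nu'=1+\partial_IP,\qquad I'=-\partial_\nu P,\qquad(I+P)'=\partial_\ell P .
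\end{equation}
For $I<0$ the apocenters are $\nu=\pm T(I)/2$, where $T(I)=2\pi(-2I)^{-3/2}-2\pi$.

For $I=0$ and $s=G\tau$ we obtain the parabola
\[
r_0=\frac{G^2}2(1+\tau^2),\qquad\sigma=\frac{G^3}2\Big(\tau+\frac{\tau^3}3\Big),\qquad e^{if}=\frac{1+i\tau}{1-i\tau},
\]
which is singular at $\sigma=\pm iG^3/3$. Put $d=|\sigma-iG^3/3|$. For $0\le\Im\sigma<G^3/3$ and $|\Re\sigma|\le3G^3$ we have $d\asymp G^3|\tau-i|^2$ and $|r_0|\asymp(Gd)^{1/2}$.

Fix a large constant $R$, and set
\[
Y=\frac{G^3}3-\frac32\log G .
\]
On the strip $|\Im\sigma|\le G^3/3-R$ the function $\nu_0(\sigma)=\sigma-f$ satisfies $|\nu_0'-1|=G/|r_0|^2\le1/4$. So it is bi-Lipschitz, and it preserves both coordinate axes. Since $|\Im f|\le\frac32\log G+C$, its image contains the strip $|\Im\nu|\le Y-2R$. On the upper half of this strip
\begin{equation}\label{d}
d\ge c(R+|\Re\nu|).
\end{equation}

Close to the singularity we need a different origin of time. Move the origin of $s$ to the zero of $a$ near $iG$, and multiply $a$ and $b$ by reciprocal constants. This turns \eqref{LC1} into
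\begin{equation}\label{LC2}
a=i\mathsf s/\sqrt2,\qquad b=\sqrt2J\,\mathsf c-i\mathsf s/\sqrt2 .
\end{equation}
With these $a,b$ define $\tilde\nu=iG^3/3+\int_0^sab\,ds+i\log(a/b)$. Then $\tilde\nu-\nu$ is a function of $I$ alone, so \eqref{eqs} also holds in the variables $(\tilde\nu,I)$. This function vanishes at $I=0$. By scaling it is holomorphic and $O(G^3)$ for $|I|\le cG^{-2}$. Hence $|\tilde\nu-\nu|\le CG^5|I|$ there.

\begin{lem}\label{dom}
There are constants $c,C$, independent of $R$, such that the following holds.

(i) Suppose that either $I_*=0$ and $|\Im\nu_*|\le|\Re\nu_*|$, or $(I_*,\nu_*)$ is real, $-G^{-3}\le I_*<0$ and $|\nu_*|\le T(I_*)/2$. Put $\rho=(G^3+|\nu_*|)^{1/3}$. Then $r(I,\nu)$ is holomorphic, with $|r|\asymp\rho^2$, for $|I-I_*|\le c\rho^{-2}$ and $|\nu-\nu_*|\le c\rho^3$.

(ii) Suppose that $0\le\Im\nu_*\le Y-2R$ and $|\Re\nu_*|\le2G^3$, and let $d=d(\nu_*)$. Then $r(I,\tilde\nu)$ is holomorphic, with $|r|\asymp(Gd)^{1/2}$, for $|I|\le cG/d$ and $|\tilde\nu-\nu_*|\le cd$.

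In both cases $P$ is holomorphic, and for real $\ell$ it satisfies $|P|\le C|r|^{-3}$ and $|\partial_\ell P|\le CG^{-1/2}|r|^{-3}$.
\end{lem}

\begin{proof}
For (i), use the variables $s/\rho$, $J/\rho$ and $\rho^2I$ in \eqref{LC1}. The base points then range over a compact set on which $r/\rho^2$ is analytic and does not vanish. As $\nu/\rho^3=\sigma/\rho^3+O(G^{-3})$ and $\partial_s\sigma=r$, the implicit function theorem applies uniformly.

For (ii), the base point in \eqref{LC2} satisfies $|a|\asymp|s_*|\asymp(d/G)^{1/2}$ and $|b|\asymp G$. Let $|s-s_*|\le c'|s_*|$ and $|I|\le cG/d$. Then $a$ and $b$ change by relative amounts $O(c+c')$, and $\partial_s\tilde\nu=r-J/r$ is close to $r_0$, where $|s_*r_0|\asymp d$. At $s=s_*$ the value of $\tilde\nu$ differs from $\nu_*$ by $O(cd)$. For $c\ll c'\ll1$ we can therefore solve for $s$.

In both cases $|r|\ge cG^{1/2}$ and $|J/r^2|$ is small. The bounds on $P$ follow from \eqref{multi}, \eqref{P} and $M_{20},M_{02}=O(G^{-1/2})$.
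\end{proof}

\subsection{The perturbed manifolds}

Fix $\lambda>0$ and put $\epsilon=G^{-2}e^{-3Y}$. Define $I_n<0$ by $T(I_n)=2\pi n$, and choose an even $n=n(G)$ such that
\begin{equation}\label{choice}
T'(I_n)\,\epsilon\to\lambda\qquad\text{as }G\to\infty .
\end{equation}
Then $|I_n|\asymp\epsilon^{2/5}\asymp n^{-2/3}$. Let $I_0$ be a complex parameter with $|I_0-I_n|\le c|I_n|$, and let $\vartheta=O(I_n^2)$ be the mean in $\ell$ of $\partial_IP(I_0,-\pi n,\ell)$. We consider two families of solutions of \eqref{eqs}, in real time $\ell$, which depend on a complex phase $|\phi|\le G^3/2$:
\begin{align*}
\text{incoming:}&\qquad(I,\nu)=\big(I_0,\,-\pi n+(1+\vartheta)\phi\big)\quad\text{at }\ell=-\pi n,\\
\text{outgoing:}&\qquad(I,\nu)=\big(I_0,\,\pi n+\phi\big)\quad\text{at }\ell=\pi n .
\end{align*}
They play the role of the unstable and stable manifolds of infinity.

Lemma \ref{dom}(i) and Cauchy's estimate give $|\partial_\nu P|\le C\rho^{-9}$ and $|\partial_IP|\le C\rho^{-4}$, where $\rho=(G^3+|\ell|)^{1/3}$. So the incoming solutions exist for $-\pi n\le\ell\le-G^3$, the outgoing ones exist for $G^3\le\ell\le\pi n$, and both satisfy
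\begin{equation}\label{far}
|I-I_0|\le C\rho^{-6},\qquad|\nu-\ell-\phi|\le C/G .
\end{equation}
For bounded $\phi$ the same bounds hold for the incoming solutions up to $\ell=2G^3$. The outgoing solutions form a holomorphic graph $I=\mathcal I^+(\nu,\ell)$ over $|\nu-\ell|\le0.45G^3$.

Let $W^{[k]}(r)$ be the Fourier coefficients of $W$ in $\ell$. The Melnikov function is
\[
\mathcal M(\phi)=\int_\R\partial_\ell W\big(r_0(\sigma),\nu_0(\sigma)-\phi\big)\,d\sigma=\sum_kikL^{[k]}e^{-ik\phi},\qquad L^{[k]}=\int_\R W^{[k]}(r_0)e^{ik\nu_0}\,d\sigma .
\]
Shifting the path of integration extends it to $|\Im\phi|\le Y-2R$. Fix a large number $B$, and let $\mathcal R$ be the rectangle $|\Re\phi|\le B$, $|\Im\phi|\le Y-2R$.

\begin{prop}\label{through}
For $\phi\in\mathcal R$ the incoming solution extends up to $\ell=G^3+2\pi$, holomorphically in $(I_0,\phi,\mu,\bar\mu)$. For $G^3\le\ell\le G^3+2\pi$ it satisfies
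\[
|I|\le CR^{-1/2}G^{-2},\qquad|\nu-\ell|\le0.4G^3,\qquad I=\mathcal M(\phi)+O(G^{-3}).
\]
\end{prop}

\begin{proof}
By real analyticity we may assume $\Im\phi\ge0$. At $\ell=-G^3$ we pass to the variable $\tilde\nu$. By \eqref{far}, this changes the phase by $O(1/G)$. We use Lemma \ref{dom}(ii) with $\nu_*=\ell+\phi$. By \eqref{d}, on our time interval
\[
\int|r_0|^{-3}d\ell\le CR^{-1/2}G^{-3/2},\qquad\int|r_0|^{-3}\frac dG\,d\ell\le\frac CG .
\]
As long as the solution stays in the polydiscs of that lemma, with halved radii, the third and the first equations in \eqref{eqs} give
\begin{equation}\label{near}
|I|\le C|r_0|^{-3}+CR^{-1/2}G^{-2},\qquad|\tilde\nu-\ell-\phi|\le C/G .
\end{equation}
We have $R\le d\le CG^3$. So, for $R$ and then $G$ large, these bounds keep the solution strictly inside the halved polydiscs. Hence it exists on the whole interval, and \eqref{near} holds there. Returning to $\nu$ at the end changes the phase by at most $CR^{-1/2}G^3$. This proves the first two bounds.

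By Cauchy's estimate and \eqref{near}, replacing the solution by $(0,\ell+\phi)$ in $\int\partial_\ell P\,d\ell$ causes an error of at most
\[
CG^{-1/2}\int|r_0|^{-3}\Big(G^{-3/2}\frac dG+\frac1{Gd}\Big)d\ell\le CG^{-3}.
\]
On the parabola, \eqref{P} gives $\partial_\ell P\,d\ell=(1+O(|r_0|^{-5}))\,\partial_\ell W\,d\sigma$. This correction, the tails $|\ell|\ge G^3$ of the Melnikov integral, and the values of $P$ at both ends contribute $O(G^{-3})$. Since $I=O(G^{-6})$ at $\ell=-G^3$, the last formula follows.
\end{proof}

\section{The difference between the manifolds}\label{s6}

The following proposition is proved in Section \ref{s7}.

\begin{prop}\label{mel}
There are real constants $A_1,A_3\neq0$ such that, as $G\to\infty$ with $|\mu|\le G^{-1/2}$,
\[
L^{[1]}=G^{-2}e^{-Y}\big(A_1\mu+o(|\mu|)\big),\qquad L^{[3]}=G^{-2}e^{-3Y}\big(A_3+o(1)\big).
\]
\end{prop}

\subsection{An almost periodic function of the phase}

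Along an incoming solution put $\Delta(\phi,\ell)=I-\mathcal I^+(\nu,\ell)$. The graph of $\mathcal I^+$ is invariant. So, with brackets denoting the difference of the values at $I$ and at $\mathcal I^+$,
\begin{equation}\label{lin}
\partial_\ell\Delta=-[\partial_\nu P]-\partial_\nu\mathcal I^+\,[\partial_IP]=O(\rho^{-7})\,\Delta .
\end{equation}
The coefficient is holomorphic, and the bound is valid while $|\Delta|\le c\rho^{-2}$. Write $\Delta(\phi)=\Delta(\phi,G^3)$. By Proposition \ref{through}, on $\mathcal R$ we have $\Delta=O(G^{-2})$ and $\Delta=\mathcal M+O(G^{-3})$.

At time $-\pi n+2\pi$ the incoming solution with phase $\phi$ is at
\[
I=I_0+O(|I_n|^{9/2}),\qquad\nu=-\pi n+(1+\vartheta)(\phi+2\pi)+O(G^3|I_n|^{7/2}).
\]
This is the reason for the factor $1+\vartheta$. Up to these errors it is the initial condition with phase $\phi+2\pi$. Similarly, the outgoing solutions have energy $I_0+O(|I_n|^{9/2})$ at time $\pi n-2\pi$. The equations are $2\pi$-periodic in $\ell$. Cauchy's estimates in $I_0$ and $\phi$, together with \eqref{lin}, therefore give on a slightly smaller rectangle
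\begin{equation}\label{cocycle}
\Delta(\phi+2\pi)=\Delta(\phi,G^3+2\pi)+O(|I_n|^3)=e^{\gamma(\phi)}\Delta(\phi)+O(|I_n|^3),
\end{equation}
where $\gamma=O(G^{-7})$ is holomorphic.

We correct $\Delta$ to a periodic function by a classical device; compare \cite{Ge}. If $\gamma$ is holomorphic on a rectangle of half height $Y'$, consider for $0<\Re\phi<2\pi$ the Cauchy integral
\[
\beta(\phi)=\frac1{4\pi i}\int_{-iY'}^{iY'}\gamma(\zeta)\cot\frac{\zeta-\phi}2\,d\zeta .
\]
By Plemelj's formula it continues holomorphically to a solution of $\beta(\phi+2\pi)-\beta(\phi)=\gamma(\phi)$. On a rectangle smaller by one unit, $|\beta|\le CY'\sup|\gamma|$. Apply this first to $\gamma$, and then to the additive error in \eqref{cocycle}. We obtain a $2\pi$-periodic holomorphic function
\begin{equation}\label{per}
\tilde\Delta=\big(1+O(G^{-4})\big)\Delta+O(G^3|I_n|^3)=\mathcal M+O(G^{-3})
\end{equation}
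on a strip $|\Im\phi|\le Y-C$. It is holomorphic in the parameters and real for real arguments. Note that $G^3|I_n|^3=o(\epsilon)$. Integrating on the edges of the strip, we see that the coefficient $c_k$ of $e^{-ik\phi}$ in $\tilde\Delta$ satisfies
\begin{equation}\label{ck}
|c_k|\le CG^{-2}(Ce^{-Y})^{|k|},\qquad|c_k-ikL^{[k]}|\le CG^{-3}(Ce^{-Y})^{|k|}.
\end{equation}

\begin{prop}\label{kick}
Fix $\hat\mu\in\mathbb C$, let $\mu=e^{-2Y}\hat\mu$, and put
\[
F(\phi)=6A_3\sin3\phi+2\Re\big(iA_1\hat\mu e^{-i\phi}\big).
\]
For $\phi$ in a bounded complex set, $\Delta(\phi)=(1+o(1))\,c(I_0)+\epsilon F(\phi)+o(\epsilon)$, where $c$ is holomorphic in $I_0$ and $c=O(e^{-2Y})$.
\end{prop}

\begin{proof}
First let $\mu=0$. The equations then have period $2\pi/3$, and the construction above can be carried out with this period. It gives a function $\tilde\Delta_*$ which satisfies \eqref{per} and \eqref{ck}, and whose harmonics are all multiples of three. By Proposition \ref{mel},
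\[
\tilde\Delta_*=c_*+6A_3\epsilon\sin3\phi+o(\epsilon).
\]
By \eqref{far} and Rouch\'e's theorem, some incoming solution with $\phi=O(1/G)$ has $\nu=0$ at $\ell=0$. The equations are reversible under $(\nu,\ell)\mapsto(-\nu,-\ell)$, so this solution is also outgoing, and $\Delta$ vanishes for it. Hence $c_*=O(\epsilon)$. By \eqref{per}, $\tilde\Delta=\tilde\Delta_*+o(\epsilon)$ for $\mu=0$ and bounded $\phi$.

Now apply Schwarz's lemma to \eqref{ck} on the bidisc of radius $G^{-1/2}$ in $(\mu,\bar\mu)$. For $\mu=e^{-2Y}\hat\mu$ it gives $c_0(\mu)-c_0(0)=O(e^{-2Y})$ and
\[
c_1(\mu)-c_1(0)=iL^{[1]}+O\big(G^{-5/2}e^{-3Y}\big)=iA_1\hat\mu\,\epsilon+o(\epsilon).
\]
The harmonics with $|k|\ge2$ change by a total of $O(e^{-4Y})=o(\epsilon)$. The proposition follows with $c=c_*+c_0(\mu)-c_0(0)$.
\end{proof}

\subsection{Proof of Theorem \ref{kepler}}

Take $\mu$ as in Proposition \ref{kick}. Since $e^{-2Y}=o(|I_n|)$, equation \eqref{lin} continues the incoming solution up to $\ell=\pi n$. There its energy and phase are
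\[
I_0+\big(1+O(G^{-4})\big)\Delta(\phi)\qquad\text{and}\qquad\nu-\ell=\phi+O(1/G).
\]
Near the apocenters $P=O(|I_n|^3)$ and $\partial_IP=O(I_n^2)$. Hence, in passing between the times $\mp\pi n$ and the sections $\nu=\mp T(I)/2$, we may treat $I$ and $\nu-\ell$ as constant and identify $J$ with $G+I$. The errors are $o(\epsilon)$ in the energy and $o(1)$ in the phase.

The map $\mathcal P_{\mu,G}$ is exact, so the real circle $J=G+I_n$ meets its image. With Proposition \ref{kick}, this gives $c(I_n)=O(\epsilon)$. By Cauchy's estimate, $c$ varies by $O(\epsilon e^{-2Y}/|I_n|)=o(\epsilon)$ on $|I_0-I_n|\le C\epsilon$. Along a subsequence, $c/\epsilon$ therefore converges to a constant $c_\infty$.

On the section put $J=G+I_n+\epsilon p$ and $\varphi=-\ell-\lambda p/2$. These coordinates have constant Jacobian. By \eqref{choice}, $T(I)=2\pi n+\lambda p+o(1)$ for bounded $p$. As $n$ is even, the point $(\varphi,p)$ lies on an incoming solution with phase $\phi=\varphi+o(1)$ modulo $2\pi$. This solution reaches the next apocenter at $\ell=\lambda\bar p/2-\phi+o(1)$ modulo $2\pi$. Thus $\mathcal P_{\mu,G}$ converges to
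\[
\bar p=p+c_\infty+F(\varphi),\qquad\bar\varphi=\varphi-\lambda\bar p .
\]
The convergence holds on bounded complex sets, and hence with all derivatives. The limit is exact, so $c_\infty=0$.

Finally take $3\varphi$, or $3\varphi+\pi$, as the new angle $q$, and $-3\lambda p$ as the new momentum. We obtain \eqref{fam} with $k=18\lambda|A_3|$. The parameter $\nu$ is an invertible real linear function of $\hat\mu$, because $A_1\ne0$. Since $\lambda>0$ and $\hat\mu$ are arbitrary, the theorem is proved. \qed

\section{Computation of the Melnikov potential}\label{s7}

We prove Proposition \ref{mel}. Write $\zeta_k=e^{2\pi ik/3}$. From $\sum m_k\zeta_k=\mu$ and $\sum m_k\zeta_k^2=\bar\mu$ we get
\[
M_{21}=-3^{-3/2}\mu+O(|\mu|^2),\qquad M_{30}=3^{-3/2}+O(|\mu|).
\]
By \eqref{multi},
\begin{equation}\label{harm}
W^{[1]}=-\frac3{16}M_{21}r^{-4}+O(|\mu|\,|r|^{-6}),\qquad W^{[3]}=-\frac5{16}M_{30}r^{-4}+O(|r|^{-6}).
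\end{equation}

Move the path of integration in $L^{[k]}$ to the line $\Im\sigma=G^3/3-1$. Put $p=i(\sigma-iG^3/3)$, so that $\Re p=1$. On this line the formulas for the parabola give
\[
|r_0|\ge c(G|p|)^{1/2},\qquad|e^{-if}|\le CG^{3/2}.
\]
For fixed $p$, as $G\to\infty$,
\[
r_0=(2Gp)^{1/2}(1+o(1)),\qquad e^{-if}=\frac{2G^2}{r_0}(1+o(1)).
\]
Also $e^{ik\sigma}=e^{kp}e^{-kG^3/3}$ and $G^{3k/2}e^{-kG^3/3}=e^{-kY}$. By dominated convergence and Hankel's formula, for $k=1,3$,
\[
G^2e^{kY}\int r_0^{-4}e^{ik(\sigma-f)}\,d\sigma\ \longrightarrow\ 2^{k/2-2}\int_{\Re p=1}\frac{e^{kp}}{p^{2+k/2}}\,\frac{dp}i
=2^{k/2-2}\,\frac{2\pi\,k^{1+k/2}}{\Gamma(2+k/2)}=:N_k>0 .
\]
The remainders in \eqref{harm} contain a further factor $|r_0|^{-2}=O(1/G)$, and so do not contribute to the limit. The proposition follows, with
\[
A_1=\frac3{16}\,3^{-3/2}N_1,\qquad A_3=-\frac5{16}\,3^{-3/2}N_3 .
\]
This completes the proofs of Theorems \ref{main} and \ref{univ}.

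\begin{thebibliography}{GMPS}

\bibitem[BT]{BT} P. Berger and D. Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019), 1234--1288.

\bibitem[DN]{DN} A. Duca and V. Nersesyan, \emph{Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. (2025).

\bibitem[FS]{FS} E. Fontich and C. Sim\'o, \emph{The splitting of separatrices for analytic diffeomorphisms}, Ergodic Theory Dynam. Systems 10 (1990), 295--318.

\bibitem[GM]{GM} M. Garrido and P. Mart\'in, \emph{Universal dynamics in a family of Celestial Mechanics models}, arXiv:2610.09966.

\bibitem[GMP]{GMP} M. Garrido, P. Mart\'in and J. Paradela, \emph{Parabolic saddles and Newhouse domains in Celestial Mechanics}, arXiv:2411.02761.

\bibitem[Ge]{Ge} V. Gelfreich, \emph{A proof of the exponentially small transversality of the separatrices for the standard map}, Comm. Math. Phys. 201 (1999), 155--216.

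\bibitem[GTS]{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, \emph{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity 20 (2007), 241--275.

\bibitem[GK]{GK} A. Gorodetski and V. Kaloshin, \emph{On the Hausdorff dimension of oscillatory motions in three-body problems}, arXiv:2610.25750.

\bibitem[GMPS]{GMPS} M. Guardia, P. Mart\'in, J. Paradela and T. M. Seara, \emph{Hyperbolic dynamics and oscillatory motions in the 3 body problem}, arXiv:2207.14351.

\bibitem[GMS]{GMS} M. Guardia, P. Mart\'in and T. M. Seara, \emph{Oscillatory motions for the restricted planar circular three body problem}, Invent. Math. 203 (2016), 417--492.

\bibitem[GP]{GP} M. Guardia and J. Paradela, \emph{Partially hyperbolic dynamics in the 3-body problem}, arXiv:2512.02133.

\bibitem[GPSV]{GPSV} M. Guardia, J. Paradela, T. M. Seara and C. Vidal, \emph{Symbolic dynamics in the restricted elliptic isosceles three body problem}, arXiv:2012.04696.

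\bibitem[Ka]{Ka} A. Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979), 529--547.

\bibitem[LS]{LS} J. Llibre and C. Sim\'o, \emph{Oscillatory solutions in the planar restricted three-body problem}, Math. Ann. 248 (1980), 153--184.

\bibitem[Mo62]{Mo2} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem[Mo73]{Mo} J. Moser, \emph{Stable and random motions in dynamical systems}, Ann. of Math. Studies 77, Princeton, 1973.

\bibitem[OA]{OA} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint, September 2026, github.com/openai/math.

\bibitem[Pes]{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), 55--114.

\bibitem[Pet]{Pt} T. Y. Petrosky, \emph{Chaos and cometary clouds in the solar system}, Phys. Lett. A 117 (1986), 328--332.

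\bibitem[Sl]{Sl} S. Slijep\v cevi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361.

\bibitem[Tu]{Tu} D. Turaev, \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity 16 (2003), 123--135.

\bibitem[ZSUC]{ZS} G. M. Zaslavsky, R. Z. Sagdeev, D. A. Usikov and A. A. Chernikov, \emph{Weak chaos and quasi-regular patterns}, Cambridge University Press, 1991.

\end{thebibliography}

\end{document}
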